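\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{que}[thm]{Question}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\w}{\widetilde}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{$B$-rigidity of flag spheres up to twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the moment-angle manifolds of flag spheres are cohomologically rigid in every dimension. Two of them have isomorphic cohomology rings if and only if they are homeomorphic, and this happens if and only if the spheres differ by a sequence of explicit twists. For flag polytopes the manifolds are then diffeomorphic.
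\end{abstract}
\maketitle

\section{Introduction}
Throughout, $K$ is a finite simplicial complex on a set $V$ of $m$ vertices, $MF(K)$ is the set of its missing faces, and $\kk$ is a field. We call $K$ \emph{flag} if all its missing faces are edges. By a \emph{sphere} we mean a Gorenstein* complex, that is, a generalized homology sphere. The moment-angle complex $\ZZ_K$ of a sphere is a closed manifold \cite{Cai}.

How much does the cohomology ring of $\ZZ_K$ remember? The combinatorial form of this problem is due to Buchstaber \cite{B08}.
\begin{que}\label{que:1}
When does $H^*(\ZZ_K)\cong H^*(\ZZ_{K'})$ force $K$ and $K'$ to be isomorphic?
\end{que}
A complex determined by its ring is called \emph{$B$-rigid}. The topological form is the following (see \cite{FMW15,BEMPP}).
\begin{que}\label{que:2}
Does the cohomology ring determine a moment-angle manifold up to homeomorphism, or up to diffeomorphism in the polytopal case?
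\end{que}

Fan, Ma and Wang \cite{FMW15} proved that flag $2$-spheres without $4$-belts are $B$-rigid, and Erokhovets \cite{E20} did the same for the duals of ideal almost Pogorelov polytopes. In higher dimensions, flag spheres with the separable circuit condition are determined by their bigraded rings \cite{FMW20}, and $B$-rigidity of spheres is preserved by joins \cite{AB23}. These results answer Question~\ref{que:2} by recovering the sphere itself. That is impossible in general: Bosio \cite{Bos} used his \emph{puzzle moves} to construct different flag polytopes with diffeomorphic moment-angle manifolds. For toric manifolds, the analogue of Question~\ref{que:2} has a negative answer \cite{FGIL}.

In this paper we answer both questions for the family of all flag spheres, with no condition on the dimension or on belts (Theorem~\ref{thm:main}). The ring determines the sphere up to one kind of move, which we call a twist, and twists do not change the manifold. A twist is a puzzle move whose cutting locus is allowed to be singular. The statement is parallel to Whitney's $2$-isomorphism theorem for graphs \cite{Wh}.

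Several ideas come from earlier work. Recognizing subcomplexes by their factors of degree $3$ comes from \cite{FMW15}, and rotating two coordinates in $\mathrm U(2)$ comes from \cite{Bos}. Bruns and Gubeladze \cite[Chapter 5]{BG} used the conjugacy of maximal tori to compare multigradings. The derivations $\iota_u$ below were studied in \cite{AB24,LPSS}.

\section{Definitions}
We identify a subset $J\subset V$ with the full subcomplex $K_J$, and we omit the braces around one-element sets. Homology has coefficients in $\kk$ unless stated otherwise.

\begin{Def}
Let $K$ be flag. We write $v\sim w$ if $\{v,w\}$ is an edge. For $X\subset V$, let $\lk X$ be the set of vertices adjacent to every vertex of $X$. Put $B_v=V\setminus(v\cup\lk v)$. A \emph{cone point} of $J$ is a vertex of $J$ adjacent to all its other vertices.
\end{Def}
A set with a cone point is acyclic. A set without one is the union of its missing edges.

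Let $K$ be a flag sphere of dimension $n-1$. The link of a face is again a flag sphere. The link of a ridge is a missing edge, and the link of a face with $n-2$ vertices is an induced cycle of length at least $4$. For a vertex $w$ of a facet $\sigma$, define $w^\sigma$ by $\lk(\sigma\setminus w)=\{w,w^\sigma\}$. Alexander duality gives $\w H^i(J)\cong\w H_{n-2-i}(V\setminus J)$, so the complement of a set with a cone point is acyclic. In particular $B_v$ is connected. If $n\ge2$, every vertex of $\lk v$ has a neighbor in $B_v$.

\begin{Def}\label{def:twist}
Let $\omega=\{a,c\}$ be a missing edge of a flag complex $K$. The \emph{bridges} of $\omega$ are the connected components of $V\setminus(\omega\cup\lk\omega)$. The \emph{twist} of $K$ along a bridge $U$ is the flag complex $K^U$ obtained by interchanging $a$ and $c$ in all edges whose other end is in $U$. The same rule defines a bijection $\kappa\colon MF(K)\to MF(K^U)$. Two complexes are \emph{twist-equivalent} if they become isomorphic after finitely many twists.
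\end{Def}

\begin{thm}[Hochster, Baskakov, Buchstaber--Panov; see {\cite[\S4.5]{BP}}]
There is a decomposition
\[R:=H^*(\ZZ_K;\kk)=\bigoplus_{J\subset V}R_J,\qquad R_J=\w H^*(J),\]
in which $\w H^d(J)$ has degree $|J|+d+1$. The product $R_IR_J$ is zero if $I\cap J\neq\varnothing$. Otherwise it is induced, up to sign, by the inclusion $K_{I\cup J}\subset K_I*K_J$.
\end{thm}
If $K$ is a sphere, the product into the top degree $m+n$ realizes Alexander duality. For each $u\in V$ there is a derivation $\iota_u$ of $R$ of degree $-1$. It vanishes on $R_J$ if $u\notin J$, and it is the restriction $R_J\to R_{J\setminus u}$, up to sign, if $u\in J$ \cite{AB24,LPSS}.

Let $K$ be flag. For $X\subset B_y$, let $\delta_{y,X}\in\w H^0(y\cup X)$ be the class of the function that is $1$ at $y$ and $0$ on $X$. For a missing edge $\omega=\{a,c\}$ put $e_\omega=\pm\delta_{a,c}$. The classes $e_\omega$ form a basis of $R^3$. We use four consequences of the product formula.
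\begin{enumerate}[(P1)]
\item Let $f\in\w H^0(J)$, where $J$ is disjoint from $y\cup X$. Consider a closed walk in $J\cup X\cup y$ that passes through $y$ once, between $w\in J$ and $x\in J$. The value of $f\delta_{y,X}$ on it is $\pm(f(w)-f(x))$.
\item If $\tau$ is a face and the sets $X_y\subset B_y$ ($y\in\tau$) are disjoint, then $\prod_{y\in\tau}\delta_{y,X_y}$ is represented, up to sign, by the cochain dual to $\tau$.
\item A nonzero class in $R_J$ is divisible by $e_{\{a,c\}}$ if and only if $a,c\in J$ and the class restricts to zero on $J\setminus a$ and on $J\setminus c$. Indeed, multiplication by $e_{\{a,c\}}$ is the Mayer--Vietoris connecting map for this cover of $J$.
\item $e_\omega e_\eta\neq0$ if and only if $\eta\subset\lk\omega$.
\end{enumerate}
Let $\mm\subset R$ be the ideal of elements of positive degree. Then $\mm^{d+1}$ lies in the sum of the groups $\w H^i(J)$ with $i\geq d$. For a flag sphere, (P2) applied to a facet gives $\mm^n\neq0=\mm^{n+1}$. So the ring determines $n$ and $m$ among flag spheres.

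\begin{Def}
Let $K$ and $K'$ be flag spheres. A bijection $\phi\colon MF(K)\to MF(K')$ is \emph{admissible} if some isomorphism of graded algebras $H^*(\ZZ_K;\kk)\to H^*(\ZZ_{K'};\kk)$ sends each $e_\omega$ to a multiple of $e_{\phi(\omega)}$. We abbreviate $\phi(\{w,x\})$ to $\phi(wx)$.
\end{Def}

\section{Results}
Our main theorem is as follows.
\begin{thm}\label{thm:main}
For flag spheres $K$ and $K'$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $H^*(\ZZ_K;\kk)\cong H^*(\ZZ_{K'};\kk)$ as graded algebras, for some field $\kk$.
\item $H^*(\ZZ_K;\mathbb Z)\cong H^*(\ZZ_{K'};\mathbb Z)$ as graded rings.
\item $\ZZ_K$ and $\ZZ_{K'}$ are homeomorphic.
\item $K$ and $K'$ are twist-equivalent.
\end{enumerate}
If $K$ and $K'$ are polytopal, these conditions hold if and only if $\ZZ_K$ and $\ZZ_{K'}$ are diffeomorphic.
\end{thm}
The implications (c)$\Rightarrow$(b)$\Rightarrow$(a) are clear, and we prove (d)$\Rightarrow$(c) first. For (a)$\Rightarrow$(d), we turn an isomorphism into an admissible bijection. We then show that, locally, missing edges with a common vertex are sent to missing edges with a common vertex. Finally we twist $K'$ until these local data fit together into a simplicial isomorphism.

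\subsection{Twists preserve the manifold}
Let $\Omega_K\subset\mathbb C^V$ be the set of points whose vanishing coordinates form a face of $K$. It deformation retracts onto $\ZZ_K$ \cite[\S4.7]{BP}.

\begin{lem}\label{lem:twist}
Let $K^U$ be a twist of a flag sphere $K$. There is a diffeomorphism $\Phi\colon\Omega_K\to\Omega_{K^U}$ commuting with the diagonal circle action. The complex $K^U$ is a flag sphere, and $\kappa$ is admissible.
\end{lem}
\begin{proof}
Let $U$ be a bridge of $\omega=\{a,c\}$, and let $W=V\setminus(U\cup\omega\cup\lk\omega)$. Put $p_X=\prod_{v\in X}|z_v|^2$ and $s=p_U/(p_U+p_W)$. No edge joins $U$ to $W$, so $s$ is smooth on $\Omega_K$ and on $\Omega_{K^U}$. Choose a smooth path $g\colon[0,1]\to\mathrm U(2)$ that is the coordinate swap on $[0,\frac13]$ and the identity on $[\frac23,1]$. Let $\Phi$ apply $g(s(z))$ to $(z_a,z_c)$ and fix the other coordinates.

Where $s=0$, the vanishing coordinates lie in $U\cup\omega\cup\lk\omega$, and there the transposition of $a$ and $c$ carries $K$ to $K^U$. Where $s=1$, they lie outside $U$, and there the two complexes agree. Where $0<s<1$, they lie in $\omega\cup\lk\omega$, and the only condition on $(z_a,z_c)$ is that it be nonzero. So $\Phi$ is a diffeomorphism. Hence $H^*(\ZZ_{K^U})$ satisfies Poincar\'e duality over every field. As $K^U$ has no cone point, it is a sphere by the Avramov--Golod theorem \cite[Theorem 4.6.8]{BP}.

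The basis of $H_3(\Omega_K)$ dual to the $e_\eta$ consists of small $3$-spheres in the coordinates $\eta$, the other coordinates being fixed and nonzero. Unless $\eta$ meets both $U$ and $W$, we can choose this sphere inside $\{s\le\frac13\}$ (if $\eta$ meets $U$) or inside $\{s\ge\frac23\}$ (if it does not). If $\eta$ meets both, choose $(z_a,z_c)$ so that the path $g(t)(z_a,z_c)$ avoids the coordinate axes. In each case $\Phi$ sends the sphere of $\eta$ to the sphere of $\kappa(\eta)$, up to homotopy and sign.
\end{proof}

\begin{lem}\label{lem:homeo}
If the flag spheres $K$ and $K'$ are twist-equivalent, then $\ZZ_K$ and $\ZZ_{K'}$ are homeomorphic. If both are polytopal, the manifolds are diffeomorphic.
\end{lem}
\begin{proof}
For $n\le2$ the complexes are isomorphic. Let $n\ge3$, so that $m+n\geq9$, and put $\nu=m-n$. Let $q\colon\Omega_K\to O_K\subset\RR_{\ge0}^V$ be the orbit map $z\mapsto(|z_v|^2)$. The space $O_K$ is a union of open orthants, one of dimension $m-|\sigma|$ for each face $\sigma$. So its one-point compactification $O_K^+$ has the integral homology of $S^\nu$, and based maps $(\RR^j\times O_K)^+\to S^{j+\nu}$ are classified by degree.

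Call a closed framed $(m+n)$-submanifold $Z\subset\RR^j\times\Omega_K$ a \emph{core} if its inclusion is a homotopy equivalence and its Pontryagin--Thom map factors, up to homotopy, through $(\RR^j\times O_K)^+$. The second map in this factorization has degree $\pm1$, because $[Z]$ generates $H_{m+n}(\Omega_K;\mathbb Z)$. So any two cores are framed cobordant, after reversing a normal vector if necessary.

The map $\Phi$ pulls cores back to cores. To see this, choose a continuous $\chi\colon[0,1]\to[0,1]$ equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Define $h\colon O_K\to O_{K^U}$ by replacing the coordinates $(r_a,r_c)$ with $\chi(s)(r_a,r_c)+(1-\chi(s))(r_c,r_a)$. The straight-line homotopy from $q\Phi$ to $hq$ is stationary outside $\frac13<s<\frac23$, and it preserves $r_a+r_c$ and all other coordinates. Hence it is a proper homotopy in $O_{K^U}$. It is also invariant under the diagonal circle.

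Next we realize $\ZZ_K$ as a core. Let $cK\subset\RR^V_{\geq0}$ be the set of points whose support is a face. By the double suspension theorem for generalized homology spheres (see \cite[\S10.4]{Dav}), $cK\times\RR^2\cong\RR^{n+2}$. The map
\[\ZZ_K\times(0,\infty)^V\to cK\times\Omega_K,\qquad (z,r)\mapsto\big((r_v(1-|z_v|^2))_v,\ (\sqrt{r_v}\,z_v)_v\big)\]
is an open embedding. On its image $r_v=t_v+|z_v|^2$, where $(t,z)$ are the coordinates of the target. So it presents $\ZZ_K$ as a core with $j=n+2$.

By topological transversality \cite[Essay III]{KS}, we obtain a framed cobordism between $\ZZ_K$ and $\ZZ_{K'}$ in $\RR^j\times\Omega_K\times[0,1]$. Retracting onto $\ZZ_K$ gives a normal cobordism between the identity and a homotopy equivalence $\ZZ_{K'}\to\ZZ_K$. The manifolds are simply connected, so this equivalence is homotopic to a homeomorphism \cite{Wall,KS}.

For polytopal $K$, the smooth manifold $\ZZ_K$ is a regular level set of $q$ followed by a linear map to $\RR^\nu$ \cite[\S6.1]{BP}. So it is a smooth core with $j=0$, and we get a smooth normal cobordism. If $m+n$ is even, this cobordism has odd dimension and surgery turns it into an $h$-cobordism. If $m+n$ is odd, divide all the maps and homotopies above by the free diagonal circle action. The same argument gives a diffeomorphism $\ZZ_{K'}/S^1\to\ZZ_K/S^1$ that is compatible, up to homotopy, with the inclusions into $\Omega_K/S^1$. It therefore lifts to the circle bundles.
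\end{proof}

\subsection{Blocks and polygons}
We turn to (a)$\Rightarrow$(d), and we may assume that $\kk$ is algebraically closed. By \cite[Theorem B and its proof]{AB23}, if $K=K_1*K_2$, then $K'=K_1'*K_2'$ with $H^*(\ZZ_{K_i};\kk)\cong H^*(\ZZ_{K_i'};\kk)$. A twist of a factor is a twist of the join. For $n\leq 2$, a sphere is determined by $m$ and $n$. So \emph{until the end of the proof, $n\geq3$ and the spheres considered are not joins.}

\begin{lem}\label{lem:bridge}
Let $\omega=\{w,x\}$ be a missing edge. Intersection gives bijections from the bridges of $\omega$ to the components of $B_w\setminus x$, and to the components of $B_w\cap\lk x$. The number of bridges is $1+\dim\w H_{n-3}(\lk\omega)$.
\end{lem}
\begin{proof}
The sets $B_w$ and $V\setminus(w\cup\lk\omega)$ are acyclic, and in each of them the link of $x$ is $B_w\cap\lk x$. By Mayer--Vietoris, this link has the same homology as either set with $x$ deleted. The count follows from Alexander duality.
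\end{proof}

A \emph{block} of $B_w$ is a maximal connected subgraph that has an edge and has no cut vertex of its own. By the lemma, the blocks containing $x$ correspond to the bridges $U$ of $\{w,x\}$. We denote them by $b(w,x,U)$. The neighbors of $x$ in a block form a connected set. Hence, in a block with at least three vertices, every edge lies in a triangle.

We call $\{w,x\}$ \emph{separating} if it has at least two bridges, that is, if $x$ is a cut vertex of $B_w$. We call $x$ an \emph{anchor} of $w$ if $\{w,x\}$ is separating or is the link of a ridge.

\emph{Every block of $B_w$ contains at least two anchors of $w$.} Indeed, let $x$ be any vertex of $b=b(w,x,U)$. Choose $t\in U\cap\lk w$ and a facet $\sigma\supset\{w,t\}$. Then $w^\sigma\in U\cap B_w$. Either $w^\sigma$ lies in $b$, or it is separated from $x$ by a cut vertex in $b\setminus x$. So $b$ has an anchor other than $x$.

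\begin{Def}
A set $L\subset V$ is an \emph{axis} if $\w H_{n-3}(L)\neq0$ and $N=\lk L$ contains at least two missing edges. We then call $N$ a \emph{polygon}, and we call the components of $V\setminus(L\cup N)$ its \emph{gaps}.
\end{Def}

\begin{lem}\label{lem:axis}
Let $L$ be an axis and $N=\lk L$.
\begin{enumerate}[\rm(a)]
\item $\dim L=n-3$, and $\w H_{n-3}(L)$ is spanned by one cycle. This cycle involves every $(n-3)$-face and every vertex of $L$.
\item For every $(n-3)$-face $\rho$ of $L$, the set $N$ is a proper subset of the cycle $\lk\rho$. Each gap contains exactly one of the arcs of $\lk\rho\setminus N$. The outside neighbors of the gap are the vertices of $L$ and the two vertices of $N$ that bound this arc.
\end{enumerate}
\end{lem}
\begin{proof}
The cycle $\lk\rho$ contains $N$, and $|N|\geq3$. So it contains no vertex of $L$, and $\dim L=n-3$. Let $h\ne0$ be an $(n-3)$-cycle with vertex set $L_0\subset L$. Linking with $h$ is a linear form $\ell$ on $H_1(V\setminus L_0)$, and $\ell(\lk\rho)=\pm h(\rho)$. This form vanishes on every cycle that misses some $u\in N$, because $h$ bounds $u*h$.

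Fix three vertices $u_1,u_2,u_3\in N$. It follows that $\ell$ has the same value on all closed walks $u_1\to u_2\to u_3\to u_1$ in which each leg avoids the third vertex. The cycles $\lk\rho$ are such walks. So this value is nonzero, and $h(\rho)\neq0$ for every $\rho$. Since $h$ was arbitrary, $\w H_{n-3}(L)$ has dimension one. Moreover, no connected subset of $V\setminus(L_0\cup\{u_1,u_2,u_3\})$ has all three $u_i$ as neighbors, for it would give a null-homologous walk of this kind. Hence $L=L_0$, and each gap has at most two neighbors in $N$.

If $N=\lk\rho$, then $L*N$ carries the fundamental class, and $K$ is a join. So $N$ is a disjoint union of paths, say $g$ of them. By Alexander duality there are $g$ gaps. The $g$ arcs lie in different gaps, since two arcs together have at least three ends. Finally, each vertex of $L$ lies in some $\rho$, so it has a neighbor in each gap.
\end{proof}

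Write $\omega_\gamma\subset N$ for the two \emph{ends} of a gap $\gamma$. The pairs $\omega_\gamma$ and the edges of $N$ are the \emph{sides} of $N$. They form a cycle through all of $N$. The other missing edges of $N$ are its \emph{diagonals}. A polygon has no cone point, and none of its vertices is adjacent to both ends of a gap. An edge that lies in a polygon is a \emph{polygon edge}; its link is the axis. For $w\in N$, define the \emph{far part}
\[F_N(w)=B_w\cap\Big(N\cup\bigcup_{w\notin\omega_\gamma}\gamma\Big).\]

\begin{lem}\label{lem:far}
Let $N\ni w$ be a polygon with axis $L$.
\begin{enumerate}[\rm(a)]
\item $F_N(w)$ is a connected union of blocks of $B_w$.
\item Suppose that $x\in F_N(w)$ and $\{w,x\}$ is not a side of $N$. Then $\lk\{w,x\}\setminus L$ is empty or is one vertex of $N$. Hence $\{w,x\}$ lies in no other polygon, and it is not separating unless $x\in N$.
\item Let $x\in N\cap B_w$ and let $U$ be a bridge of $\{w,x\}$. Then $b(w,x,U)\subset F_N(w)$ if and only if $U$ meets $N$. In that case the outside neighbors of $U$ are $\{w,x\}\cup L$, so $U$ determines $N$.
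\item A block of $B_w$ lies in the far part of at most one polygon.
\item Two polygon edges in a common face are disjoint.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The rest of $B_w$ lies in the gaps ending at $w$. Each of these is attached within $B_w$ only at its other end. Also $F_N(w)$ has at least two vertices, since otherwise $N$ would be a $4$-cycle or would have only one missing edge.

(b) A neighbor of $w$ outside $L$ lies in $N$ or in a gap ending at $w$. In the second case it is not adjacent to $x$. Two common neighbors in $N$ would give a $4$-cycle in $N$, or a vertex of $N$ adjacent to both ends of a gap. For the last sentence, a subset of $\lk\{w,x\}$ with $\w H_{n-3}\ne0$ has no cone point. So it lies in $L$, and it equals $L$ by Lemma~\ref{lem:axis}(a).

(c) The set $V\setminus(\{w,x\}\cup L)$ has two components, one for each arc of the cycle of sides. If the arc is a single side, the component is a gap ending at $w$. If the arc consists of two edges, the component is one vertex of $\lk\{w,x\}$. In all other cases the component is a bridge that meets $N$, and its vertices adjacent to $x$ lie in $F_N(w)$.

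(d) Let $b\subset F_N(w)\cap F_{N_2}(w)$. Either $b=B_w$ or $b$ contains a cut vertex of $B_w$. So by (b), $b$ contains a vertex $x\in N_2$. By (b) again, $N_2=N$ or $x\in N$. In the latter case (c) gives $N_2=N$.

(e) Suppose that $\{y,w\}\subset N_1$ and $\{y,t\}\subset N_2$ are edges and $w\sim t$. Then $w\in L_2\setminus L_1$. Choose $u\in N_2\cap B_y$. As $u\sim w$, we have $u\in F_{N_1}(y)$, and $\{y,u\}$ is not a side of $N_1$. This contradicts (b).
\end{proof}

A block is \emph{plain} if it lies in no far part. A bridge of $\omega$ is \emph{plain} if it meets no polygon containing $\omega$. For separating $\omega=\{w,x\}$, parts (b) and (c) show that $U$, $b(w,x,U)$ and $b(x,w,U)$ are either all plain or all not plain.

Let $x,u\in B_w$ be distinct. We say that $u$ is \emph{free for $(w,x)$} if $B_u$ contains a triangle $\{w,y,y_2\}$ with $y\sim x$.

\begin{lem}\label{lem:free}
Let $x$ be an anchor of $w$.
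\begin{enumerate}[\rm(a)]
\item If $u\in B_w\setminus x$ is not free for $(w,x)$, then there is a polygon $N\ni w,u$ with $u,x\in F_N(w)$. In particular, $u$ is free if $u$ and $x$ lie in a common plain block.
\item If $x$ lies in a plain bridge $U$ of a missing edge $\{w,x_0\}$, then $w$ and $x$ have a common neighbor in $U$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Suppose that some $y\in\lk\{w,x\}$ is not adjacent to $u$. As $u$ is not free, $\lk\{w,y\}\subset\lk u$. So $\lk\{w,y\}$ is an axis whose polygon $N$ contains $w,y,u$. Since $x\sim y$, we have $x\in F_N(w)$. If there is no such $y$, then $\lk\{w,x\}\subset\lk u$, so $\lk\{w,x\}$ contains no ridge. Hence $\{w,x\}$ is separating, and $\lk\{w,x\}$ is an axis whose polygon contains $w,x,u$.

(b) Otherwise $\lk\{w,x\}\subset\lk x_0$. As in (a), $w,x,x_0$ then lie in a polygon, so $U$ is not plain.
\end{proof}

\subsection{Matching the missing edges}
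Primes refer to $K'$.

\begin{lem}\label{lem:torus}
If $R\cong R'$, there is an admissible bijection. Every admissible bijection is induced by an isomorphism under which the two multigradings have a common refinement.
\end{lem}
\begin{proof}
Identify $R$ with $R'$. The multigradings are actions of two tori in the linear algebraic group of graded automorphisms of $R$. Maximal tori are conjugate \cite[11.3]{Bor}, so after changing the isomorphism the two tori commute. The lines $\kk e_\omega$ are the weight spaces of the first torus on $R^3$. They are therefore stable under the second, and they coincide with its weight spaces. For the second assertion, argue in the subgroup that preserves each of these lines.
\end{proof}

Fix an admissible $\phi$, and identify $R=R'$ by such an isomorphism. If $\w H^d(J)$ has dimension one, its generator $z$ lies in $R'_{J'}$ for a single set $J'$. We call $J'$ the \emph{weight} $\wt(z)$. This applies to $\delta_{w,J}$ when $J$ is connected, and $\wt(e_\omega)=\phi(\omega)$. Classes with nonzero product have disjoint weights.

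\begin{lem}\label{lem:link}
Let $S$ be an axis or the link of a nonempty, nonmaximal face, and let $d=\dim S$. There is a set $S'\subset V'$ with $\phi(MF(S))=MF(S')$, such that some nonzero class in $\w H^d(S')$ restricts to zero on all proper subsets.
\end{lem}
\begin{proof}
Let $z$ generate $\w H^d(S)$. It restricts to zero on proper subsets, and $z\in\mm^{d+1}$ by (P2). Let $z^*$ generate $\w H^{n-2-d}(V\setminus S)$. Then $z^*\in\mm^{n-1-d}$. For a link this follows from (P2), and for an axis it follows from (P3) applied to a missing edge of the polygon. Put $S'=\wt(z)$. Since $zz^*$ is the top class, these two memberships force $z\in\w H^d(S')$.

Let $z_1\neq0$ be a restriction of $z$ to a subset of $S'$. By (P3) in $K$, the class $z$ is divisible by $e_\omega$ for all $\omega\in MF(S)$. By (P3) in $K'$, so is $z_1$. Also $z_1\in\mm^{d+1}$, because the derivations $\iota'_{v}$ preserve the powers of $\mm$. Hence each $K$-homogeneous component of $z_1$ lies in some $\w H^i(J)$ with $J\supset S$ and $i\geq d$. So $\deg z_1\geq\deg z$, and the subset is all of $S'$. By (P3), both $MF(S)$ and $MF(S')$ now consist of the missing edges whose classes divide $z$.
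\end{proof}

The set $S'$ has no cone point, so it depends only on $\phi$. For $S=\lk\tau$ we denote it by $S'_\tau$. We record two consequences.

First, let $L$ be an axis with polygon $N$, and put $N'=\lk L'$. By (P4), a missing edge $\omega$ lies in $N$ exactly when $e_\omega e_\eta\ne0$ for all $\eta\in MF(L)$. So $\phi(MF(N))=MF(N')$, and $L'$ is an axis. By symmetry, $N\mapsto N'$ is a bijection between the polygons of $K$ and those of $K'$.

Second, let $v$ be a vertex. The class in $\w H^{n-2}(S'_v)$ is dual to a nonzero class in $\w H_0(V'\setminus S'_v)$ that dies when any vertex of $S'_v$ is added. So $V'\setminus S'_v$ has at least two \emph{full} components, meaning components in which every vertex of $S'_v$ has a neighbor.

\subsection{Recovering the vertices}
The next lemma says that derivations of the same multidegree as $\iota_u$ behave like a multiple of $\iota_u$ on each block of $B_u$ that contains a triangle.

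\begin{lem}\label{lem:der}
Let $\partial$ be a derivation of $R$ of degree $-1$ that maps $R_J$ to $R_{J\setminus u}$ if $u\in J$, and to zero otherwise. For $w\in B_u$ and $x\in J\subset B_w\setminus u$ put
\[\lambda(w,J,x)=f(w)-f(x),\qquad\text{where } f=\partial\delta_{w,J\cup u}.\]
Suppose that $u$ is free for $(w,x)$, and let $U$ be the bridge of $\{u,w\}$ containing $x$. Then, up to sign, $\lambda(w,J,x)$ depends only on the block $b(u,w,U)$.
\end{lem}
\begin{proof}
All equalities below are up to sign. Clearly $\lambda(w,J,x)$ does not change when $x$ moves within a component of $J$.

\emph{Step 1.} Let $y\in B_u\cap\lk\{w,x\}$ and $r\in B_w\setminus(J\cup u)$. Suppose that $r\sim y$, or that some path from $w$ to $x$ has its interior in $B_y\setminus u$. We claim that $\lambda(w,J\cup r,x)=\lambda(w,J,x)$.

The derivation $\theta=\partial\iota_r+\iota_r\partial$ vanishes on $R_I$ unless $I$ contains both $u$ and $r$. Put $\alpha=\delta_{w,J\cup\{u,r\}}$. Let $X=B_y\setminus J$ if $r\sim y$, and $X=B_y\setminus(J\cup u)$ otherwise. Then $X$ contains exactly one of $u$ and $r$. So $\alpha\delta_{y,X}=0$ and $\theta\delta_{y,X}=0$, which gives $(\theta\alpha)\delta_{y,X}=0$. In both cases some path from $w$ to $x$ has its interior in $J\cup X$; in the first case this holds because $B_y$ is connected. By (P1), $\theta\alpha$ has the same value at $w$ and at $x$. This is the claim.

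\emph{Step 2.} For an edge $\{y,w\}$ of $B_u$, choose $w_1\in B_y\cap\lk w$ and put $\lambda_{yw}=\lambda(y,B_y\setminus u,w_1)$. By Lemma~\ref{lem:bridge}, this number depends only on $y$ and on the block of $B_u$ containing the edge. We claim that
\[\lambda(w,\{x\},x)=\lambda_{yw}\qquad\text{for all } x\in B_w\cap\lk y.\]
The classes $\alpha=\delta_{w,\{x,u\}}$ and $\delta=\delta_{y,B_y}$ both involve $u$. So $\alpha\delta=0$, and $(\partial\alpha)\delta=\alpha(\partial\delta)$. Evaluate both sides on a closed walk $y,w,w_1,\dots,x,y$ whose middle part lies in $B_y$. By (P1), the left side gives $\lambda(w,\{x\},x)$ and the right side gives $\lambda_{yw}$.

\emph{Step 3.} Let $\{w,y,y_2\}$ be a triangle of $B_u$. The set $D=B_w\cap\lk y$ is connected and does not contain $u$. Choose $x_2\in D\cap\lk y_2$. If $x\in D\cap J$, Step 1 gives
\[\lambda(w,J,x)=\lambda(w,J\cup D,x)=\lambda(w,J\cup D,x_2).\]
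In the sphere $\lk y_2$, the vertices $w$ and $x_2$ are joined through $B_y\cap\lk y_2$, and this set avoids $u$. So by Step 1, $\lambda(w,I,x_2)$ is independent of $I$. Taking $I=\{x_2\}$ and $I=B_w\setminus u$, we obtain
\[\lambda(w,J,x)=\lambda_{yw}=\lambda_{wy}.\]
In a block with at least three vertices every edge lies in a triangle. So the numbers $\lambda_{yw}$ are the same throughout such a block. The edge $\{w,y\}$ lies in $b(u,w,U)$ because $y\sim x$.
\end{proof}

\begin{lem}\label{lem:label}
To each block $b$ of $B_u$ with at least three vertices we can assign a vertex $\beta(u,b)\in V'$ with the following property. Suppose that $u$ is free for $(w,x)$, and that $b=b(u,w,U)$ with $x\in U$. If $x\in J\subset B_w\setminus u$ and both $J$ and $J\cup u$ are connected, then
\[\wt(\delta_{w,J\cup u})=\wt(\delta_{w,J})\sqcup\beta(u,b).\]
\end{lem}
\begin{proof}
Decompose $\iota_u$ into components that are homogeneous for the multigrading of $K'$. Each component is a derivation as in Lemma~\ref{lem:der}. For $\iota_u$, the number $\lambda$ attached to $b$ is $\pm1$. So it is nonzero for some component $\partial$. Let $\partial$ lower the $K'$-multidegree by $\mu\in\mathbb Z^{V'}$. Whenever $u$ is free for $(w,x)$ with block $b$, and $J\ni x$ is connected, $\partial\delta_{w,J\cup u}$ is a nonzero multiple of $\delta_{w,J}$. It remains to show that $\mu$ is a unit vector.

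Choose a triangle $\{w,y,y_2\}$ in $b$ and a facet $\sigma$ containing it. Write the cycle $C=\lk(\sigma\setminus\{w,y\})$ as $w,y,x_1,\dots,x_s$. It lies in $\lk y_2$, so it avoids $u$. The vertex $u$ is free for $(w,x_1)$ and for $(y,x_s)$. Hence $\delta_{w,\{x_1,\dots,x_{s-1}\}}$ and $\delta_{y,x_s}$ both lie in the image of $\partial$. Their product generates $\w H^1(C)$. If $\mu$ had a negative entry at $v'$, every class in the image of $\partial$ would involve $v'$, and this product would vanish. So $\mu\geq0$. Finally, $\partial$ is nonzero as a map $R^4\to R^3$, and these groups are supported on triples and on pairs of vertices of $K'$. So the entries of $\mu$ sum to $1$.
\end{proof}

\begin{prop}\label{prop:star}
Let $b$ be a plain block of $B_w$. The missing edges $\phi(wx)$, where $x$ runs over the anchors of $w$ in $b$, have a unique common vertex $\psi(w,b)$. If $x$ is an anchor of $w$ and both $b(w,x,U)$ and $b(x,w,U)$ are plain, then
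\[\psi(w,b(w,x,U))\neq\psi(x,b(x,w,U)).\]
\end{prop}
\begin{proof}
We begin with a computation valid for any block $b$ of any $B_w$. For $u\in b$, write $b=b(w,u,U)$ and put $b_u=b(u,w,U)$. Let $J\subset b$ be a path with distinct ends $x_1,x_2$, such that every $u\in J\setminus x_i$ is free for $(w,x_i)$, for $i=1,2$. Compute $\wt(\delta_{w,J})$ by Lemma~\ref{lem:label}, building $J$ from either end. After cancelling the interior vertices we get
\[\phi(wx_1)\sqcup\beta(x_2,b_{x_2})=\phi(wx_2)\sqcup\beta(x_1,b_{x_1}).\]
Since $\phi(wx_1)\neq\phi(wx_2)$, there is a vertex $v'$ such that
\begin{equation}\label{eq:triple}
\phi(wx_i)=\{v',\beta(x_i,b_{x_i})\},\qquad i=1,2.
\end{equation}
By Lemma~\ref{lem:free}(a), this applies to any two anchors in a plain block.

Now let $b$ be plain and let $x\in b$ be an anchor. We claim that $\beta(w,b)\in\phi(wx)$. It suffices to apply \eqref{eq:triple} in the block $b_x$ of $B_x$, to a path with one end at $w$. This is possible if $b_x$ is plain. Otherwise $b_x\subset F_N(x)$ for a polygon $N$ with axis $L$. As $b$ is plain, Lemma~\ref{lem:far}(c) gives $w\notin N$. So $w$ lies in a gap $\gamma\subset F_N(x)$. By Lemma~\ref{lem:far}(b), $\{x,w\}$ is the link of a ridge, and this ridge contains an end $p$ of $\gamma$. Choose $y\in L$ not adjacent to $w$, and a facet $\sigma\supset\{x,p,y\}$. Then $x^\sigma$ is an anchor of $x$ in $\gamma\setminus w$. By Lemmas~\ref{lem:far}(b) and~\ref{lem:free}(a), $\gamma$ contains no cut vertex of $B_x$, and each vertex of $\gamma$ is free with respect to every other anchor of $x$. So any path from $w$ to $x^\sigma$ in $\gamma$ will do. This proves the claim.

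Since $b$ has at least two anchors, $\psi(w,b)=\beta(w,b)$ is the unique common vertex. Applying \eqref{eq:triple} to $x$ and a second anchor in $b$ gives $\phi(wx)=\{\beta(w,b),\beta(x,b_x)\}$. This proves the last assertion.
\end{proof}

\subsection{Matching the gaps and bridges}
We treat two kinds of pairs $(P,Q)$ together. The first is $(N,L)$, a polygon with its axis. The second is $(\omega,\lk\omega)$, where $\omega$ or $\phi(\omega)$ is separating. Let $(P',Q')$ be $(N',L')$ or $(\phi(\omega),\lk\phi(\omega))$, respectively. By Lemma~\ref{lem:link} and (P4), $\phi$ maps $MF(P)$ onto $MF(P')$ and $MF(Q)$ onto $MF(Q')$.

A \emph{region} is a gap in the first case and a plain bridge in the second. For a component $X$ of $V\setminus(P\cup Q)$, let $\bar X$ consist of $X$ and all its neighbors. We need three observations.
\begin{enumerate}[(i)]
\item If $v$ lies in a region, then $\lk v$ contains no subset of $Q$ with $\w H_{n-3}\neq0$. Otherwise $v$ would lie in a polygon containing $P$.
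\item If $v$ lies in a region, then $\lk v$ contains neither all of $MF(P)$ nor all of $MF(Q)$. The first part is clear, and the second follows from (i) when $\w H_{n-3}(Q)\ne0$. In the remaining case $\phi(\omega)$ is separating. Let $\eta$ be a missing edge joining $v$ to $\omega$. If $MF(Q)\subset MF(\lk v)$, then $\phi(\eta)$ and $\phi(\omega)$ lie in $\lk Q'$ by (P4). So $Q'$ is an axis, and the corresponding polygon of $K$ contains $\omega$ and $v$. This is impossible.
\item If $X_1\neq X_2$, every missing edge in $\bar X_1\cap\bar X_2$ lies in $Q$, except for $\omega$ in the second case.
\end{enumerate}

\begin{lem}\label{lem:region}
For each region $X$ there is a component $X'$ of $V'\setminus(P'\cup Q')$ such that, for all $v\in X$, the set $S'_v$ meets $X'$ and lies in $\bar X'$. If $X'$ is a region, then the same construction for $\phi^{-1}$ sends $X'$ to $X$.
\end{lem}
\begin{proof}
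Let $v\in X$. By (ii), $S'_v$ contains neither $P'$ nor $Q'$, so $(P'\cup Q')\setminus S'_v$ is connected. Hence some full component $A$ of $V'\setminus S'_v$ avoids $P'\cup Q'$. It lies in one component $X'$, and $S'_v\subset\bar X'$. If $S'_v$ missed $X'$, then $A=X'$, and $S'_v$ would contain $Q'$ in the first case and $P'$ in the second. So $X'$ is the only component that $S'_v$ meets.

If adjacent vertices $v_1,v_2\in X$ gave different components, then (iii) would give $\lk\{v_1,v_2\}\subset Q$, contrary to (i). So $X'$ does not depend on $v$.

Suppose that $X'$ is a region and that it is sent to $X''$. Choose $v'\in S'_v\cap X'$. By Lemma~\ref{lem:link} and Mayer--Vietoris, $\w H^{n-3}(S'_v\cap\lk v')\neq0$. By (i), this set has a missing edge $\eta'$ that does not lie in $Q'$. In the second case $\eta'\ne\phi(\omega)$. Since $\phi^{-1}(\eta')\subset\bar X\cap\bar X''$, (iii) gives $X''=X$.
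\end{proof}

\begin{cor}\label{cor:gap}
\begin{enumerate}[\rm(a)]
\item For every polygon $N$, the map $\gamma\mapsto\gamma'$ is a bijection from the gaps of $N$ to the gaps of $N'$. Moreover $\phi(\omega_\gamma)=\omega_{\gamma'}$ and $|N|=|N'|$.
\item Let $\omega$ be separating and not a diagonal. For a plain bridge $U$, define $U'$ by Lemma~\ref{lem:region}. For a bridge $U$ meeting a polygon $N\supset\omega$, let $U'$ be the bridge of $\phi(\omega)$ that meets $N'$. Then $U\mapsto U'$ is injective.
\end{enumerate}
\end{cor}
\begin{proof}
(a) Bijectivity is Lemma~\ref{lem:region}. Let $\omega_\gamma=\{p,q\}$. As $\bar\gamma'\cap N'=\omega_{\gamma'}$, it suffices to show $\phi(\omega_\gamma)\subset\bar\gamma'$. If some $v\in\gamma$ is adjacent to both $p$ and $q$, then $\phi(\omega_\gamma)\subset S'_v\subset\bar\gamma'$. Otherwise $\lk\omega_\gamma=L$, and $\gamma$ is a plain bridge of the separating edge $\omega_\gamma$. Choose an anchor $x\neq q$ in $b=b(p,q,\gamma)$. By Lemma~\ref{lem:free}(b), $p$ and $x$ have a common neighbor $v\in\gamma$. So $\psi(p,b)\in\phi(px)\subset S'_v\subset\bar\gamma'$. The same holds at $q$, and by Proposition~\ref{prop:star} these two vertices make up $\phi(\omega_\gamma)$. Finally, a polygon with $k\geq3$ vertices and $g$ gaps has $k(k-3)/2+g$ missing edges. Hence $|N|=|N'|$.

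(b) Let $U$ be plain and let $N\supset\omega$ be a polygon. Then $U$ lies in the gap $\gamma$ of $N$ with ends $\omega$. For $v\in U$ we get $S'_v\subset\bar\gamma'$, so $U'\subset\gamma'$ by (a). Hence $U'$ is plain. Injectivity on plain bridges now follows from Lemma~\ref{lem:region}. On the other bridges it follows from Lemma~\ref{lem:far}(c).
\end{proof}

\subsection{Untwisting}
By Lemma~\ref{lem:twist}, we may replace $(K',\phi)$ by $(K'^{\,U'},\kappa\phi)$. All the results above then apply to the new pair.

\begin{lem}\label{lem:psi}
After finitely many twists of $K'$, there is a map $\psi\colon V\to V'$ such that:
\begin{enumerate}[\rm(a)]
\item $\psi(w)=\psi(w,b)$ for every plain block $b$ of $B_w$;
\item $\psi$ restricts to an isomorphism $N\to N'$ on every polygon, and $\psi(\omega_\gamma)=\phi(\omega_\gamma)$ for every gap.
\end{enumerate}
\end{lem}
\begin{proof}
We first describe the effect of twisting $K'$ along a bridge of a missing edge $\eta=\{a,c\}$. For each missing edge $\zeta\neq\eta$ there is a \emph{natural} bijection $\zeta\to\kappa(\zeta)$, which fixes the vertices outside $\eta$.

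($\alpha$) Suppose that $\zeta$ shares a vertex with another missing edge $\zeta_2$, and that $\kappa(\zeta)$ shares a vertex with $\kappa(\zeta_2)$. Then the natural bijection takes the first shared vertex to the second. So if $x$ is an anchor in a plain block $b$ and $\phi(wx)\neq\eta$, then $\psi(w,b)$ changes by the natural bijection of $\phi(wx)$.

($\beta$) Let $N'$ be a polygon of which $\eta$ is not a diagonal. If $N'\cap\eta=\{a\}$, then $N'\cap B_a$ lies in one bridge of $\eta$, by Lemma~\ref{lem:far}(a) and (b). If $\eta$ is a side of $N'$, then $N'\setminus\eta$ lies in one bridge. So on $MF(N')$, the map $\kappa$ is induced either by the identity or by the transposition of $a$ and $c$. This gives an isomorphism from $N'$ onto the new polygon, which restricts to the natural bijection on each missing edge other than $\eta$.

\emph{Step 1.} We arrange that for each polygon there is an isomorphism $\pi_N\colon N\to N'$ with $\pi_N(\omega_\gamma)=\phi(\omega_\gamma)$ for all gaps. By Corollary~\ref{cor:gap}(a), only the cyclic order of the sides is at issue, and there is nothing to do if $|N|=3$. If $|N|\geq4$, two consecutive sides of $N'$ that are not both edges span a bridge of a diagonal. Twisting along this bridge interchanges the two sides. So every cyclic order can be reached. A diagonal lies in only one polygon, so by ($\beta$) the other polygons are not disturbed.

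From now on we transport the maps $\pi_N$ by ($\beta$). For a block $b\subset F_N(w)$, put $\psi(w,b)=\pi_N(w)$. This is well defined by Lemma~\ref{lem:far}(d).

\emph{Step 2.} Let $\omega=\{w,x\}$ be separating and not a diagonal. Each bridge $U$ gives a bijection $\pi_U\colon\omega\to\phi(\omega)$, namely
\[w\mapsto\psi(w,b(w,x,U)),\qquad x\mapsto\psi(x,b(x,w,U)).\]
We claim that twisting along a bridge $W'$ of $\phi(\omega)$ reverses $\pi_U$ if $W'=U'$, and leaves it unchanged otherwise. If $U$ is not plain, this follows from ($\beta$). If $U$ is plain, choose an anchor $x_2\neq x$ in $b(w,x,U)$ and write $\phi(wx_2)=\{\pi_U(w),x_2'\}$. By Lemmas~\ref{lem:free}(b) and~\ref{lem:region}, $x_2'\in\bar U'$. This vertex is outside $\phi(\omega)$ and is not adjacent to $\pi_U(w)$, so $x_2'\in U'$. The claim follows.

By Corollary~\ref{cor:gap}(b), we can now make all the $\pi_U$ for $\omega$ equal. The edge $\phi(\omega)$ is not a diagonal, so ($\beta$) applies to every polygon. By ($\alpha$) and ($\beta$), the bijections belonging to any other separating edge that is not a diagonal are all composed with the same natural bijection. So we can treat these edges one after another.

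At the end, two blocks of $B_w$ with a common vertex $x$ have the same value $\psi(w,b)$. If $\{w,x\}$ is a diagonal of $N$, both blocks lie in $F_N(w)$; otherwise Step 2 applies. Since $B_w$ is connected, $\psi(w,b)$ is independent of $b$. This defines $\psi(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to show that the map $\psi$ of Lemma~\ref{lem:psi} is an isomorphism.

(1) \emph{If $w$ lies in a facet $\sigma$ that contains no polygon edge at $w$, then $\psi(w)\in\phi(ww^\sigma)$.} This is clear if $w^\sigma$ lies in a plain block of $B_w$. Otherwise $w^\sigma\in F_N(w)$ for some $N$. If $\{w,w^\sigma\}$ is a side of $N$, use Lemma~\ref{lem:psi}(b). If not, Lemma~\ref{lem:far}(b) shows that the ridge $\sigma\setminus w$ contains a vertex of $N$, which is excluded.

(2) \emph{If $\tau$ is a nonempty face, $w\in\lk\tau$, and no polygon edge joins $w$ to $\tau$, then $\psi(w)\in S'_\tau$.} Extend $\tau\cup w$ to a facet $\sigma$. If (1) applies, then $\psi(w)\in\phi(ww^\sigma)\subset S'_\tau$. Otherwise $\sigma$ contains an edge $\{w,y\}$ of a polygon $N$, with $y\notin\tau$. Then $N\subset\lk\tau$, so $\psi(w)\in N'\subset S'_\tau$.

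(3) \emph{$\psi$ maps every edge $\{w,t\}$ to an edge.} We may assume that $\{w,t\}$ is not a polygon edge. Suppose first that some $y\in\lk\{w,t\}$ is joined to $w$ by an edge of a polygon $N$. By Lemma~\ref{lem:far}(e) and (2), $\psi(t)\in S'_{\{w,y\}}=L'$. Since $\psi(w)\in N'$, we are done. The same holds with $w$ and $t$ interchanged.

Now suppose that there is no such $y$ for either vertex. Choose a facet $\sigma\supset\{w,t\}$, and put $C=\lk(\sigma\setminus\{w,t\})$ and $J=C\cap B_w$. No vertex $u\in J\setminus w^\sigma$ is adjacent to $t$. Nor is $u$ adjacent to all of $\lk\{w,t\}$, since $\{w,t\}$ is not a polygon edge. So $u$ is free for $(w,w^\sigma)$, and Lemma~\ref{lem:label} gives $\phi(ww^\sigma)\subset\wt(\delta_{w,J})$. As $\delta_{w,J}\,\delta_{t,t^\sigma}\neq0$, the sets $\phi(ww^\sigma)$ and $\phi(tt^\sigma)$ are disjoint. By (1) they contain $\psi(w)$ and $\psi(t)$, respectively. So $\psi(w)\neq\psi(t)$.

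Suppose that $\{\psi(w),\psi(t)\}=\phi(\eta)$ is a missing edge. By (2), $\phi(\eta)\subset S'_v$ for all $v\in\lk\{w,t\}$. So $\eta$ lies in $\lk(\lk\{w,t\})$. This subset of $C$ contains $w$ and $t$, and it is not a polygon, so $\eta$ is its only missing edge. Hence $\eta$ is $\{w,w^\sigma\}$ or $\{t,t^\sigma\}$. Both contradict the disjointness just proved.

(4) \emph{If $\{w,x\}$ is the link of a ridge, then $\psi(w)\neq\psi(x)$.} Choose a bridge $U$ of $\{w,x\}$. If $b(w,x,U)$ and $b(x,w,U)$ are both plain, use Proposition~\ref{prop:star}. Otherwise we may assume that $x\in F_N(w)$. If $x\in N$, use Lemma~\ref{lem:psi}(b). So let $x$ lie in a gap $\gamma$ with ends $p,q\neq w$. Then $\psi(w)$ is outside $\bar\gamma'$, and it is not adjacent to both $\psi(p)$ and $\psi(q)$. If $x$ is adjacent to both $p$ and $q$, we are done by (3).

Suppose instead that $x\not\sim q$. The sphere $\lk x$ does not lie in $p\cup L$, so it has a vertex $v\in\gamma$. The sphere $\lk\{x,v\}$ does not lie in $p\cup L$ either, since it would then equal $L$ and we would have $x\in N$. So it has a vertex $v_2\in\gamma$. By Lemma~\ref{lem:far}(e), one of $\{x,v\}$ and $\{x,v_2\}$ is not a polygon edge. By (2) and Lemma~\ref{lem:region}, $\psi(x)\in\bar\gamma'$. Hence $\psi(x)\neq\psi(w)$.

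By (3), $\psi$ maps facets to facets. By (4), the set of facets in its image is closed under passing to an adjacent facet. So $\psi$ is surjective, and it is bijective on vertices because $m=m'$. The two complexes have the same number of missing edges, so $\psi$ is an isomorphism of graphs, and hence of flag complexes. This proves (a)$\Rightarrow$(d). Lemma~\ref{lem:homeo} gives the remaining assertions.
\end{proof}

\subsection{Applications}
Theorem~\ref{thm:main} compares two flag spheres. If the isomorphism respects the bigrading, as in \cite{FMW20}, then $K'$ may be arbitrary.

\begin{cor}\label{cor:bigraded}
Let $K$ be a flag sphere, and let $K'$ be any simplicial complex that is not a cone. If $H^*(\ZZ_K;\mathbb Z)\cong H^*(\ZZ_{K'};\mathbb Z)$ as bigraded rings, then $K'$ is a flag sphere twist-equivalent to $K$, and $\ZZ_{K'}$ is homeomorphic to $\ZZ_K$.
\end{cor}
\begin{proof}
The bigraded groups determine the graded Betti numbers of the face ring over every field. These numbers detect flagness and the Gorenstein property. So $K'$ is a flag sphere, and Theorem~\ref{thm:main} applies.
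\end{proof}
We have not proved that the singly graded ring detects flagness in all dimensions, which is Problem~1 of \cite{E20}. This is why $K'$ is assumed to be flag in Theorem~\ref{thm:main}.

We can now answer Question~\ref{que:1} for flag spheres.
\begin{cor}
A flag sphere $K$ is determined among flag spheres by $H^*(\ZZ_K)$ if and only if $K^U$ is isomorphic to $K$ for every bridge $U$ of every missing edge. In that case it is determined by its bigraded ring among all complexes that are not cones.
\end{cor}
The condition holds when no missing edge has two bridges, because every twist is then induced by a transposition. For $n\geq3$ this covers flag spheres without induced $4$-cycles, and barycentric subdivisions of boundaries of convex polytopes. In both classes, $\lk\omega$ is empty or a cone for every missing edge $\omega$.

Finally, an isomorphism between the cohomology rings of quasitoric manifolds induces a bigraded isomorphism for their moment-angle manifolds (\cite[Lemma 3.7]{CPS}, \cite[Proposition 3.5]{BEMPP}). So Corollary~\ref{cor:bigraded} and Lemma~\ref{lem:homeo} give the following.
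\begin{cor}
Let $M$ be a quasitoric manifold over a flag polytope $P$, and let $M'$ be a quasitoric manifold over any simple polytope $P'$. If $H^*(M;\mathbb Z)\cong H^*(M';\mathbb Z)$, then the dual spheres of $P$ and $P'$ are twist-equivalent, and $\ZZ_P$ is diffeomorphic to $\ZZ_{P'}$.
\end{cor}

\end{document}
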